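\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\sA}{\mathsf A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\bT}{\mathbf T}
\DeclareMathOperator{\Curl}{Curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}

\title{Stability and breakdown of expanding gases surrounded by vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

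\begin{abstract}
We decide the stability of every affine motion of the three-dimensional isentropic Euler equations with a physical vacuum boundary, for every adiabatic exponent $\gamma>1$. Each such motion has an asymptotic velocity matrix. If this matrix is invertible, the motion is stable. If it is singular, we show that arbitrarily small smooth perturbations break down in finite time. The second case occurs exactly when $\gamma>2$. We also prove that stability does not depend on affine structure: every smooth solution that expands linearly in all directions is stable, whatever its shape, density and vorticity. This yields the physical vacuum version of Grassin's global existence theorem on arbitrary domains.
\end{abstract}

\section{Introduction}

An isentropic gas that fills a bounded region $\Omega(t)\subset\R^3$ and is surrounded by vacuum obeys
\begin{equation}\label{euler}
\pa_t\rho+\dv(\rho u)=0,\qquad \rho(\pa_tu+u\cdot\nabla u)+\nabla\rho^\gamma=0\qquad\text{in }\Omega(t),
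\end{equation}
where $\gamma>1$. The boundary $\pa\Omega(t)$ is transported by $u$. On it we impose $\rho=0$ and the \emph{physical vacuum condition} $-\infty<\pa_n\rho^{\gamma-1}<0$.

Sideris \cite{Si17} found a family of global solutions, the \emph{affine motions}. The particle with label $y$ in the unit ball is located at $A(t)y$, and
\begin{equation}\label{ode}
\rho(t,A(t)y)=\frac1{\det A(t)}\Big[\frac{\gamma-1}{2\gamma}(1-|y|^2)\Big]^{\frac1{\gamma-1}},\qquad
\ddot A=(\det A)^{1-\gamma}A^{-\top},\quad \det A>0 .
\end{equation}
Had\v zi\'c and Jang \cite{HJ} proved that all affine motions are nonlinearly stable when $\gamma\le\frac53$, and asked what happens beyond this range. Shkoller and Sideris \cite{SS} reached every $\gamma>1$ under the additional hypothesis that $\det A(t)$ grows like $t^3$. That hypothesis excludes the motions of \cite{Si17} whose ellipsoids flatten to a disc or a segment after rescaling. Our main theorem covers all affine motions.

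\begin{theorem}[Classification of affine motions]\label{T1}
Let $\gamma>1$ and let $A$ solve \eqref{ode}. Then $A_\infty=\lim_{t\to\infty}\dot A(t)$ exists, and the following dichotomy holds.
\begin{enumerate}
\item[(i)] If $\det A_\infty>0$, all small smooth perturbations are global and stay close to the affine motion.
\item[(ii)] If $\det A_\infty=0$, there are arbitrarily small smooth perturbations that break down in finite time.
\end{enumerate}
Case (ii) occurs if and only if $\gamma>2$. Thus every affine motion is stable precisely when $1<\gamma\le2$.
\end{theorem}

The stability in (i) is due to \cite{HJ,SS}. Part (ii) shows that the hypothesis of \cite{SS} is necessary, even for global existence alone. We obtain (i) as a special case of a theorem in which affine structure plays no role.

\begin{theorem}[Linear expansion is stable]\label{T2}
Let $\gamma>1$. Every global smooth solution of \eqref{euler} that expands linearly in all directions is nonlinearly stable. Nearby solutions also expand linearly, and their particle velocities converge at the exact rate $t^{-3(\gamma-1)}$.
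\end{theorem}

\begin{remark}
Precise versions are Theorems \ref{Taff} and \ref{Tstab}. In Theorem \ref{T2} the domain, the density and the vorticity of the background are arbitrary. We use smooth data, with smallness measured in a fixed $C^j$ norm, whereas \cite{HJ,SS} work in weighted Sobolev spaces.
\end{remark}

\begin{remark}\label{Rtype}
The proof of (ii) is by contradiction and does not describe the singularity. With one exception it does show that the singularity forms in the interior, while the vacuum boundary is an exact ellipsoid. The exception is the ribbon-shaped motions of Section \ref{Sbreak}, for which we do not rule out a self-intersection of the boundary.
\end{remark}

\subsection{Earlier work on expanding flows}

Local well-posedness with a physical vacuum is due to Coutand--Shkoller \cite{CS} and Jang--Masmoudi \cite{JM}. Ifrim and Tataru \cite{IT} treated general domains and gave a continuation criterion.

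When the sound speed is smooth across the vacuum, Serre \cite{Se97} and Grassin \cite{Gr} constructed global solutions of small density. Grassin's hypothesis is that the spectrum of $Du_0$ stays away from $(-\infty,0]$. With a physical vacuum, the closest result is that of Parmeshwar, Had\v zi\'c and Jang \cite{PHJ}, which requires a nearly ellipsoidal domain and $u_0(x)$ close to $x$. Corollary \ref{Cgr} removes both restrictions. Nonisentropic and relativistic variants are studied in \cite{RHJ} and \cite{DHL}.

Sideris \cite{Si17} showed that $A_\infty$ is invertible for $\gamma<2$, and constructed motions with $A_\infty$ of rank two for $\gamma>2$ and of rank one for $\gamma>3$. The exponent $2$ also appears in a virial argument of Serre \cite{Se15}. The idea that an undisturbed part of a flow can obstruct global smoothness goes back to \cite{Si85,MUK}.

\subsection{Methodology and plan of the paper}

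For stability we use the projective change of variables $(t,x)\mapsto(t,x)/(1+t)$, which is a symmetry when $\gamma=\frac53$ (compare \cite{Se97}). It maps all positive times to a finite interval and multiplies the pressure by a factor $\kappa$ whose square root is integrable. We then prove an energy estimate that is linear in the highest derivatives and needs no smallness. The weights are those of \cite{JM,HJ}, and as in \cite{SS} the potential energy is allowed to degenerate when $\gamma>\frac53$. Stability follows by compactness, without linearizing around the background.

For breakdown we find two particles that have the same asymptotic velocity and cannot communicate by sound after some time. A small Galilean boost of a neighbourhood of one particle then puts it on a collision course with the other, and the pressure cannot prevent the collision. This argument fails if the thin axes of the ellipsoid shrink to zero, because sound may then cross the gas infinitely often. We show that such motions are limits of motions to which it applies. This step is a matrix version of the convergence of regular solutions of an Emden--Fowler equation to the singular one \cite{JL}.

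Section \ref{Sform} contains the precise statements. Sections \ref{Svort} and \ref{Sen} give the vorticity and energy estimates. Stability is proved in Section \ref{Sstab} and breakdown in Section \ref{Sbreak}. Appendix \ref{Aode} analyses \eqref{ode}, and Appendices \ref{Acomm} and \ref{Ahardy} treat commutators and weighted inequalities.

\section{Formulation and main results}\label{Sform}

\subsection{Lagrangian formulation}

Set $\alpha=\frac1{\gamma-1}$ and $\beta=3(\gamma-1)$. Let $\Omega\subset\R^3$ be a bounded smooth domain. A \emph{weight} is a function $w\in C^\infty(\bar\Omega)$ with $w>0$ in $\Omega$, and $w=0$, $\nabla w\ne0$ on $\pa\Omega$. Let $\zeta$ be the flow map, $F=D\zeta$, $J=\det F$, and $\rho\circ\zeta=w^\alpha/J$. Define
\[
\Sigma(F)=(\det F)^{-1/\alpha}F^{-1},\qquad
(\cP_q\bT)_i=w^{-q}\pa_k(w^{1+q}\bT^k_i)=w\,\pa_k\bT^k_i+(1+q)\pa_kw\,\bT^k_i .
\]
Then \eqref{euler} is the case $\delta=1$ of
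\begin{equation}\label{lag}
\zeta_{tt}+\delta\,\cN_w(\zeta)=0,\qquad
\cN_w(\zeta):=\cP_\alpha\Sigma(D\zeta)=(1+\alpha)F^{-\top}\nabla(wJ^{-1/\alpha}).
\end{equation}
For $\delta>0$ this is the Euler system with weight $\delta w$, and for $\delta=0$ it is free transport. \emph{Smooth data} consist of a weight $w$, an orientation-preserving embedding $\zeta_0=\zeta(0)$ of $\bar\Omega$, and a velocity $\zeta_1=\zeta_t(0)$, all in $C^\infty(\bar\Omega)$. A \emph{smooth solution} is $C^\infty$ up to the boundary and is an embedding at each time. The affine motions are $\zeta=A(t)y$ on the unit ball, with $\delta=1$ and $w=(1-|y|^2)/(2+2\alpha)$.

A global smooth solution is \emph{linearly expanding} if there are $c,C_j>0$ such that, for all $t$ and all $j$,
\begin{equation}\label{LE}
|\zeta(t,y)-\zeta(t,y')|\ge c(1+t)|y-y'|,\qquad \|\zeta(t)\|_{C^j}\le C_j(1+t).
\end{equation}
On a compact time interval every smooth solution satisfies \eqref{LE}.

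\subsection{A projective rescaling}

Put $s=t/(1+t)$ and $\eta=\zeta/(1+t)$. Then $\zeta_t=\eta+(1-s)\eta_s$ and $\zeta_{tt}=(1-s)^3\eta_{ss}$. Since $\cN_w$ is homogeneous of degree $-1-\beta$, equation \eqref{lag} becomes
\begin{equation}\label{proj}
\eta_{ss}+\kappa(s)\cN_w(\eta)=0,\qquad \kappa(s)=\delta(1-s)^{\beta-2},\qquad 0\le s<1 .
\end{equation}
Let $\Lambda(s)=(1-s)^{-\max(1-\beta/2,\,0)}$. For $0<\delta\le1$,
\begin{equation}\label{Lam}
\Lambda\in L^1(0,1),\qquad \sqrt\kappa\le\Lambda,\qquad \frac{\kappa'}{2\kappa}\le\frac{\Lambda'}{\Lambda},\qquad \Lambda'\ge0 .
\end{equation}
When we work with \eqref{proj}, $F$ and $J$ refer to $\eta$.

\subsection{Notation}

We use the fields $\pa_j$ and $X_{jk}=\pa_jw\,\pa_k-\pa_kw\,\pa_j$. Note that $X_{jk}w=0$. A \emph{word} $Z$ is a product of these fields, possibly empty. Its length is $|Z|$, and $a(Z)$ is the number of factors of the form $\pa_j$. Set
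\[
\|f\|_{n,q}^2=\sum_{|Z|\le n}\int_\Omega w^{q+a(Z)}|Zf|^2\,dy,\qquad
[f]_n=\sum_{|Z|\le n}\sup_\Omega w^{a(Z)/2}|Zf|,\qquad \ell=\lceil\alpha\rceil+6 .
\]
For matrices, $|\cdot|$ is the Euclidean norm and $\Curl_FH=F^\top H-H^\top F$.

\subsection{Main theorems in Lagrangian coordinates}

\begin{theorem}[Stability]\label{Tstab}
Let $I$ be $[0,\infty)$ or $[0,T]$. Let $\bar\zeta$ be a smooth solution of \eqref{lag} on $I$, with weight $\bar w$ and parameter $\bar\delta\in[0,1]$, that satisfies \eqref{LE}. Fix $k\ge4$ and put $N=2(k+\ell)$. For every $\ve>0$ there is $\ve_0>0$ with the following property. If $\delta\in(0,1]$ and the smooth data $(w,\zeta_0,\zeta_1)$ satisfy
\begin{equation}\label{close0}
|\delta-\bar\delta|+\|(w-\bar w,\ \zeta_0-\bar\zeta(0),\ \zeta_1-\bar\zeta_t(0))\|_{C^{N+2}}\le\ve_0,
\end{equation}
then the solution $\zeta$ exists on $I$, satisfies \eqref{LE}, and
\begin{equation}\label{close}
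\sup_{t\in I}\Big(\frac{\|\zeta-\bar\zeta\|_{C^k}}{1+t}+\|\zeta_t-\bar\zeta_t\|_{C^{k-2}}\Big)\le\ve .
\end{equation}
If $I=[0,\infty)$, there is a smooth embedding $\zeta_\infty$ such that, in $C^\infty(\bar\Omega)$ as $t\to\infty$,
\begin{equation}\label{scat}
\frac{\zeta}{t}\to\zeta_\infty,\qquad t^\beta(\zeta_t-\zeta_\infty)\to\frac\delta\beta\,\cN_w(\zeta_\infty)\not\equiv0 .
\end{equation}
\end{theorem}

The choice $\bar\delta=0$, $\bar\zeta=y+tu_0(y)$ gives the following.

\begin{corollary}\label{Cgr}
Let $u_0\in C^\infty(\bar\Omega;\R^3)$ satisfy $|y-y'+t(u_0(y)-u_0(y'))|\ge c(1+t)|y-y'|$ for all $t\ge0$, and let $w$ be any weight. For all small $\delta>0$, the solution of \eqref{euler} with initial density $(\delta w)^\alpha$ and velocity $u_0$ is global and linearly expanding.
\end{corollary}

By Hadamard's global inverse theorem, the hypothesis holds for the restriction of any smooth field on $\R^3$ whose gradient is bounded and has spectrum at a positive distance from $(-\infty,0]$.

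In the next two theorems $\delta=1$. We call a global smooth solution $\bar\zeta$ \emph{strongly unstable} if its data are the $C^\infty$ limit of smooth data, with the same weight, whose solutions have finite lifespan. This property is preserved under $C^\infty$ limits of the data. With $\bar F=D\bar\zeta$ and $\bar\rho=w^\alpha/\det\bar F$, we say that $\bar\zeta$ has a \emph{finite horizon} if
\[
\int_0^\infty\big\|\bar\rho^{\frac{\gamma-1}2}\bar F^{-1}\big\|_{L^\infty}\,dt<\infty .
\]

\begin{theorem}[Breakdown]\label{Tbreak}
Let $\bar\zeta$ be a global smooth solution with a finite horizon. Suppose that two distinct labels $y_+\in\Omega$ and $y_-\in\bar\Omega$ satisfy
\begin{equation}\label{nosep}
\liminf_{t\to\infty}t^{-1}|\bar\zeta(t,y_+)-\bar\zeta(t,y_-)|=0 .
\end{equation}
Then $\bar\zeta$ is strongly unstable. The approximating solutions can be chosen to coincide with $\bar\zeta$ near $\pa\Omega$ from a fixed time until they break down.
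\end{theorem}

\begin{theorem}[Affine motions]\label{Taff}
For every solution of \eqref{ode} the limit $A_\infty$ exists. If $\det A_\infty>0$, then $A(t)y$ is linearly expanding, so Theorem \ref{Tstab} applies. If $\det A_\infty=0$, then $A(t)y$ is strongly unstable. Motions of the second kind exist if and only if $\gamma>2$.
\end{theorem}

\subsubsection*{Local well-posedness}

We use one external result on \eqref{euler}.

\begin{theorem}[{\cite[Theorems 1, 2 and 4]{IT}}]\label{Tlwp}
For $\delta>0$, smooth data launch a unique smooth solution on a maximal interval $[0,T_*)$. If $T_*<\infty$, then $\|\zeta\|_{C^3}+\|\zeta_t\|_{C^1}+\operatorname{Lip}(\zeta^{-1})$ is unbounded on $[0,T_*)$.
\end{theorem}

The results of \cite{IT} are stated in Eulerian variables, in weighted Sobolev spaces of every sufficiently high order. The quantity above bounds $\|\nabla u\|_{L^\infty}$ and $\|\nabla\rho^{\gamma-1}\|_{C^1}$, and hence the control parameters of \cite{IT}. It also keeps the vacuum boundary nondegenerate and embedded. We call $T_*$ the \emph{lifespan}.

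\subsubsection*{A priori assumptions}

Fix $N\ge2$ and $m=\lceil N/2\rceil$. In Propositions \ref{Pvort} and \ref{Pen}, $\eta$ is a smooth solution of \eqref{proj} on $[0,S)$, with $S\le1$ and $0<\delta\le1$, such that
\begin{equation}\label{apriori}
\sup_{s<S}\big([F]_m+\|J^{-1}\|_{L^\infty}\big)+\int_0^S[F_s]_m\,ds\le M .
\end{equation}
The number $M$ need not be small. Implicit constants depend on $\gamma,\Omega,N,M,w$, but not on $\delta$ or $S$. They are uniform for $w$ in a small $C^{N+2}$ neighbourhood of a given weight.

\section{Vorticity estimates}\label{Svort}

We start from Cauchy's form of the conservation of vorticity.

\begin{lemma}\label{Lcauchy}
For a $C^3$ solution of \eqref{proj}, the matrix $\omega=\Curl_FF_s$ does not depend on $s$. The same holds for $\Curl_FF_t$ and solutions of \eqref{lag}.
\end{lemma}

\begin{proof}
By \eqref{lag}, $F^\top\eta_{ss}$ is a gradient. Hence $\pa_j(\pa_k\eta\cdot\eta_{ss})$ is symmetric in $j,k$, which means that $\pa_s\omega=\Curl_FF_{ss}=0$. The proof for $\zeta$ is identical.
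\end{proof}

\begin{proposition}\label{Pvort}
Under \eqref{apriori}, for every word with $|Z|\le N$,
\[
\int_\Omega w^{1+\alpha+a(Z)}|\Curl_FDZ\eta_s|^2\lesssim\|\omega\|_{N,1+\alpha}^2+\|\eta_s\|_{N,\alpha}^2+[F_s]_m^2\|F\|_{N,1+\alpha}^2 .
\]
\end{proposition}

\begin{proof}
Apply $Z$ to $\omega=\Curl_FF_s$, and use Lemma \ref{Lcomm}(i) to replace $ZF_s$ by $DZ\eta_s$. Then $\Curl_FDZ\eta_s-Z\omega$ is a sum of products $(Z_1F)(Z_2F_s)$ with bounded coefficients, where
\[
|Z_1|+|Z_2|\le N,\qquad |Z_2|\le N-1,\qquad a(Z_1)+a(Z_2)\le a(Z).
\]
If $|Z_1|\le m$, the weighted $L^2$ norm of such a product is $\lesssim[F]_m\|F_s\|_{N-1,1+\alpha}\lesssim\|\eta_s\|_{N,\alpha}$. Otherwise $|Z_2|\le m$, and the norm is $\lesssim[F_s]_m\|F\|_{N,1+\alpha}$.
\end{proof}

\section{Energy estimates}\label{Sen}

\subsection{High-order energies}

For a matrix $H$ put $G=HF^{-1}$ and $\cQ_F(H)=J^{-1/\alpha}\big(|G|^2+\frac1\alpha(\tr G)^2\big)$. Define
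\[
\cE=\sum_{|Z|\le N}\int_\Omega w^{\alpha+a(Z)}\big(|Z\eta_s|^2+\kappa\,w\,\cQ_F(DZ\eta)\big)\,dy .
\]
By \eqref{apriori} and Lemma \ref{Lcomm}(i),
\begin{equation}\label{equiv}
\cE\simeq\|\eta_s\|_{N,\alpha}^2+\kappa\|F\|_{N,1+\alpha}^2 .
\end{equation}

\subsection{Energy identities}

\begin{lemma}\label{Lkey}
Let $F,H$ be $C^1$ paths of matrices, with $F$ in a compact subset of $\mathrm{GL}^+(3)$. Then
\[
\big|\tfrac12\pa_s\cQ_F(H)+\tr(\Sigma'(F)[H]\,H_s)\big|\lesssim|H|\big(|F_s||H|+|\Curl_FH_s|\big).
\]
\end{lemma}

\begin{proof}
We have $\Sigma'(F)[H]=-J^{-1/\alpha}F^{-1}\big(G+\frac1\alpha(\tr G)\,\mathrm{Id}\big)$. With $\tilde G=H_sF^{-1}$, the expression to be estimated is therefore $J^{-1/\alpha}\tr\big(G(\tilde G^\top-\tilde G)\big)+O(|F_s||H|^2)$. Finally, $\tilde G-\tilde G^\top=F^{-\top}(\Curl_FH_s)F^{-1}$.
\end{proof}

\begin{proposition}\label{Pen}
Under \eqref{apriori} we have $\|\eta_s(s)\|_{N,\alpha}\le C\Lambda(s)$ on $[0,S)$. Besides the usual parameters, $C$ depends only on a bound for $\|(\eta,\eta_s)(0)\|_{C^{N+1}}$.
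\end{proposition}

\begin{proof}
Let $a=a(Z)$ and $H=DZ\eta$. By Lemma \ref{Lcomm}(iii),
\[
Z\eta_{ss}+\kappa\,\cP_{\alpha+a}\big(\Sigma'(F)[H]\big)=-\kappa\mathcal R_Z,\qquad \int w^{\alpha+a}|\mathcal R_Z|^2\lesssim\|F\|_{N,1+\alpha}^2 .
\]
Multiply by $w^{\alpha+a}Z\eta_s$ and integrate by parts. There is no boundary term, because $w^{1+\alpha+a}$ vanishes on $\pa\Omega$. Summing over $Z$ gives
\[
\tfrac12\cE'=\sum_Z\int w^{1+\alpha+a}\Big(\frac{\kappa'}2\cQ_F(H)+\kappa\big(\tfrac12\pa_s\cQ_F(H)+\tr(\Sigma'(F)[H]H_s)\big)\Big)-\kappa\sum_Z\int w^{\alpha+a}\mathcal R_Z\cdot Z\eta_s .
\]
By \eqref{Lam}, the terms containing $\kappa'$ sum to at most $(\Lambda'/\Lambda)\cE$. For the others we use Lemma \ref{Lkey}, Proposition \ref{Pvort} and \eqref{equiv}, and obtain
\[
\tfrac12\cE'\le\frac{\Lambda'}\Lambda\cE+C\big(\sqrt\kappa+[F_s]_m\big)\cE+C\sqrt\kappa\,\|\omega\|_{N,1+\alpha}\sqrt\cE .
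\]
Hence $E=\sqrt\cE/\Lambda$ satisfies $E'\le C(\Lambda+[F_s]_m)E+C\|\omega\|_{N,1+\alpha}$. The coefficient of $E$ is integrable, and $\omega$ is determined by the data. Gr\"onwall's inequality bounds $E$.
\end{proof}

\subsection{Domains of dependence}

A localized form of the same identity gives finite speed of propagation up to the vacuum boundary. The speed depends on only one of the two solutions.

\begin{proposition}\label{Pdod}
There is $C_0=C_0(\gamma)$ with the following property. Let $\zeta,\bar\zeta\in C^3([t_0,t_1]\times\bar\Omega)$ solve \eqref{lag} with $\delta=1$, the same weight, and positive Jacobians. Let $\Psi(t,y)$ be Lipschitz, with
\begin{equation}\label{eik}
\pa_t\Psi\ge C_0\,\bar\rho^{\frac{\gamma-1}2}|\bar F^{-\top}\nabla\Psi|\qquad\text{a.e.}
\end{equation}
If $(\zeta,\zeta_t)=(\bar\zeta,\bar\zeta_t)$ at time $t_0$ on $\{\Psi(t_0)<0\}$, then $\zeta=\bar\zeta$ on $\{\Psi<0\}$.
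\end{proposition}

\begin{proof}
Let $\phi=\zeta-\bar\zeta$, $H=D\phi$, $G=H\bar F^{-1}$ and $\Theta=\Sigma(F)-\Sigma(\bar F)$. Set
\[
e=w^\alpha|\phi_t|^2+w^{1+\alpha}\cQ_{\bar F}(H),\qquad \mathbf q^k=2w^{1+\alpha}\Theta^k_i\phi_t^i .
\]
The equations give $e_t+\dv\mathbf q=w^{1+\alpha}\big(\pa_t\cQ_{\bar F}(H)+2\tr(\Theta H_t)\big)$.

The sets $\{\Psi(t)<0\}$ decrease with $t$. By Lemma \ref{Lcauchy}, $\Curl_FF_t=\Curl_{\bar F}\bar F_t$ on them. This identity reads $\Curl_{\bar F}H_t=F_t^\top H-H^\top F_t=O(|H|)$. Also $\Theta=\Sigma'(\bar F)[H]+O(|H|^2)$, and $H_t$ is bounded. Lemma \ref{Lkey} therefore gives $e_t+\dv\mathbf q\le Ce$ on $\{\Psi<0\}$.

Since $F=(\mathrm{Id}+G)\bar F$, wherever $|G|\le\frac12$ we have $|\Theta^\top\nu|\le C_0\bar J^{-1/\alpha}|G||\bar F^{-\top}\nu|$ for all $\nu\in\R^3$. There
\[
|\mathbf q\cdot\nabla\Psi|\le C_0\bar\rho^{\frac{\gamma-1}2}|\bar F^{-\top}\nabla\Psi|\,e\le e\,\pa_t\Psi .
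\]
Put $\chi=\max(-\Psi,0)$. As long as $|G|\le\frac12$ on $\{\Psi(t)<0\}$, we obtain $\frac d{dt}\int\chi e\le C\int\chi e$, so $\phi$ and $\phi_t$ vanish on this set. Then $G$ vanishes there too, and by uniform continuity the bound $|G|\le\frac12$ persists a little longer. A continuity argument completes the proof.
\end{proof}

\section{Proof of the stability theorem}\label{Sstab}

Let $S=1$ if $I=[0,\infty)$, and $S=T/(1+T)$ otherwise. By \eqref{LE}, $\bar\eta$ is bounded in every $C^j$ and is uniformly bi-Lipschitz. Equation \eqref{proj} then gives
\[
\|\bar\eta_s(s)\|_{C^j}\lesssim_j1+\int_0^s(1-s')^{\beta-2}ds'\lesssim\Lambda(s).
\]
Take a sequence $(\delta_n,w_n,\zeta_0^n,\zeta_1^n)$ for which the left side of \eqref{close0} tends to zero. It suffices to prove the conclusions for large $n$. Let $\eta^n$ be the rescaled solutions, and form all weighted norms with $w_n$.

\medskip\noindent\textbf{Step 1. The bootstrap.} Set
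\[
d_n(s)=\int_0^s\|\eta^n_s-\bar\eta_s\|_{N-1,\alpha}\,ds' .
\]
Since $m+\ell\le N-1$ and $2k+\ell\le N-1$, Lemma \ref{Lhardy}(ii) gives
\begin{equation}\label{dn}
\|\eta^n-\bar\eta\|_{C^k}+[F^n-\bar F]_m+\int_0^s[F^n_s-\bar F_s]_m\,ds'\lesssim d_n(s)+o(1).
\end{equation}
Hence there are $\ve_1,M>0$ such that, for large $n$ and as long as $d_n\le\ve_1$, the maps $\eta^n$ are uniformly bi-Lipschitz and satisfy \eqref{apriori}. Let $S_n$ be the supremum of those $s<S$ such that $\eta^n$ exists on $[0,s]$ and $d_n(s)\le\ve_1$. By Proposition \ref{Pen},
\begin{equation}\label{unif}
\|\eta^n_s\|_{N,\alpha}\le C\Lambda\quad\text{on }[0,S_n),\qquad\text{uniformly in }n .
\end{equation}

\noindent\textbf{Step 2. Closing the bootstrap.} We claim that $d_n(S_n)\to0$. Passing to a subsequence, assume $S_n\to S_\infty$. On compact subintervals of $[0,S_\infty)$, the maps $\eta^n,\eta^n_s$ are bounded in $C^k$ and $\eta^n_{ss}$ is bounded in $C^{k-2}$. So along a further subsequence $(\eta^n,\eta^n_s)$ converges in $C^{k-1}$, locally uniformly in $s$.

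The limit is a $C^3$ solution with the same parameter, weight and data as $\bar\eta$. It therefore equals $\bar\eta$. This is trivial if $\bar\delta=0$, and otherwise follows from Proposition \ref{Pdod} with weight $\bar\delta\bar w$ and $\Psi\equiv-1$. By \eqref{unif} and Lemma \ref{Lhardy}(iii), the integrand of $d_n$ tends to zero for each $s<S_\infty$. It is dominated by $C\Lambda\in L^1$, which proves the claim.

Thus $d_n(S_n)<\ve_1$ for large $n$. By Theorem \ref{Tlwp} we get $S_n=S$, and the solution exists on $I$. The first part of \eqref{close} follows from \eqref{dn}. The second follows by integrating
\begin{equation}\label{acc}
\zeta_{tt}=-\delta(1+t)^{-1-\beta}\cN_w(\eta)
\end{equation}
for both solutions and subtracting.

\medskip\noindent\textbf{Step 3. Higher regularity and asymptotics.} Fix a large $n$ and drop the index. Let $N'>N$ and suppose that $\|\eta_s\|_{N'-1,\alpha}\lesssim\Lambda$. Since $\lceil N'/2\rceil+\ell\le N'-1$, assumption \eqref{apriori} holds at order $N'$. Proposition \ref{Pen} then gives $\|\eta_s\|_{N',\alpha}\lesssim\Lambda$. By induction, $\|\eta_s\|_{C^j}\lesssim_j\Lambda$ for every $j$, and \eqref{LE} follows.

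If $S=1$, then $\eta(s)$ converges in $C^\infty$ to a map $\zeta_\infty$. It is bi-Lipschitz and hence an embedding. By \eqref{acc}, $\zeta_t$ converges, necessarily to $\lim\zeta/t=\zeta_\infty$. Integrating \eqref{acc} from $t$ to $\infty$ gives \eqref{scat}. On $\pa\Omega$ we have $\cN_w(\zeta_\infty)=(1+\alpha)J^{-1/\alpha}F^{-\top}\nabla w\neq0$, where $F=D\zeta_\infty$. \qed

\section{Breakdown and proof of the main theorem}\label{Sbreak}

\begin{lemma}[Collision]\label{Lcoll}
Let $\bar\zeta$ be a global smooth solution and let $y_\pm$ satisfy \eqref{nosep}. Suppose that locally Lipschitz functions $\Psi_\pm$ satisfy \eqref{eik} on $[T_0,\infty)\times\bar\Omega$, that the sets $K_\pm=\{\Psi_\pm(T_0)\le0\}$ are disjoint, and that $\Psi_\pm(t,y_\pm)<0$ for all $t\ge T_0$. Then $\bar\zeta$ is strongly unstable, and the approximating solutions can be chosen to agree with $\bar\zeta$ on $\{\Psi_-<0\}$.
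\end{lemma}

\begin{proof}
Take a smooth function $\chi$ equal to $1$ on $K_+$ and to $0$ on $K_-$. By \eqref{nosep} there are $t_n\to\infty$ such that
\[
\xi_n=\frac{\bar\zeta(t_n,y_-)-\bar\zeta(t_n,y_+)}{t_n-T_0}\to0 .
\]
Let $\zeta^n$ be the solution with data $(\bar\zeta(T_0),\ \bar\zeta_t(T_0)+\chi\xi_n)$ at time $T_0$. Apply Theorem \ref{Tstab}, for every $k$, to the reversed solution $\bar\zeta(T_0-t)$ on $[0,T_0]$. For large $n$ the solution $\zeta^n$ extends back to $t=0$, and its data there converge in $C^\infty$ to those of $\bar\zeta$.

The map $\bar\zeta+(t-T_0)\xi_n$ is also a solution, with the same deformation gradient as $\bar\zeta$. By Proposition \ref{Pdod}, as long as $\zeta^n$ exists,
\[
\zeta^n=\bar\zeta+(t-T_0)\xi_n\ \text{ on }\{\Psi_+<0\},\qquad \zeta^n=\bar\zeta\ \text{ on }\{\Psi_-<0\}.
\]
If $\zeta^n$ existed at time $t_n$, we would have $\zeta^n(t_n,y_+)=\zeta^n(t_n,y_-)$. This is impossible for an embedding, so the lifespan is at most $t_n$.
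\end{proof}

\begin{proof}[Proof of Theorem \ref{Tbreak}]
Choose $R>0$ such that the ball of radius $4R$ around $y_+$ lies in $\Omega\setminus\{y_-\}$. Choose $T_0$ so large that $\psi(t)=C_0\int_{T_0}^t\|\bar\rho^{(\gamma-1)/2}\bar F^{-1}\|_{L^\infty}<R$ for all $t\ge T_0$. Apply Lemma \ref{Lcoll} with
\[
\Psi_+=|y-y_+|-R+\psi(t),\qquad \Psi_-=2R-|y-y_+|+\psi(t).
\]
The set $\{\Psi_-(t)<0\}$ always contains $\{|y-y_+|\ge3R\}$, which is a neighbourhood of $\pa\Omega$ and contains $y_-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Taff}]
The existence of $A_\infty$ and the last assertion follow from Lemmas \ref{LA1} and \ref{LA2}(iii). If $\det A_\infty>0$, then $A(t)/(1+t)$ stays in a compact subset of $\mathrm{GL}^+(3)$, and \eqref{LE} holds.

Let $\det A_\infty=0$. Any two labels whose difference lies in $\ker A_\infty$ satisfy \eqref{nosep}. By Theorem \ref{Tbreak}, every such motion with a finite horizon is therefore strongly unstable. By Lemma \ref{LA2}(i), $A(t)=tA_\infty+A_0+o(1)$. Let $B_1$ be the matrix of the bilinear form $e\cdot A_0v$ on $\ker A_\infty^\top\times\ker A_\infty$. There are three cases.

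If $B_1$ is invertible, the horizon is finite by Lemma \ref{LA2}(ii).

If $B_1=0$, Proposition \ref{Pdense} shows that either the horizon is finite or $A$ is a limit of motions of the previous kind. Both alternatives imply strong instability.

In the remaining case, $A_\infty$ and $B_1$ both have rank one, and we call the motion a \emph{ribbon}. Choose $v\in\ker A_\infty$ and $e\in\ker A_\infty^\top$ with $|v|=\frac12$ and $e\cdot A_0v=4$. Put $f(t)=A(t)^\top e$. Then $f(t)\to A_0^\top e$ and $A^{-\top}f=e$. Moreover $\int|\dot f|\le|e|\int t|\ddot A|$. By Lemma \ref{LA2}(i), we can choose $T_0$ such that
\[
\psi(t)=\int_{T_0}^t\big(|\dot f|+C_0|e|(\det A)^{\frac{1-\gamma}2}\big)\,dt'<1\qquad\text{for all }t\ge T_0 .
\]
The functions $\Psi_\pm=1\mp f(t)\cdot y+\psi(t)$ satisfy \eqref{eik}, and the sets $K_\pm$ are disjoint. Since $f(t)\cdot v\ge3$, we have $\Psi_\pm(t,\pm v)<0$. Lemma \ref{Lcoll} applies with $y_\pm=\pm v$.
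\end{proof}

In the first two cases the singular solutions all come from Theorem \ref{Tbreak}, which justifies Remark \ref{Rtype}.

\appendix

\section{Asymptotic behavior of affine motions}\label{Aode}

The energy $\frac12|\dot A|^2+\alpha(\det A)^{1-\gamma}$ is conserved, so solutions of \eqref{ode} are global and $\dot A$ is bounded \cite{Si17}. Let $\|M\|_*$ be the sum of the singular values of $M$. This function is convex. It is smooth on invertible matrices, with gradient the orthogonal polar factor $O_M$. Along a path of invertible matrices we thus have
\begin{equation}\label{nuc}
\big|\|M\|_*'\big|\le\sqrt3|M'|,\qquad \|M\|_*''\ge\langle O_M,M''\rangle,\qquad \langle O_M,M^{-\top}\rangle\ge|M^{-1}| .
\end{equation}

\begin{lemma}\label{LA1}
The limit $A_\infty$ exists. If it has rank $r<3$, then $r(\gamma-1)>2$. In particular $r\in\{1,2\}$ and $\gamma>2$.
\end{lemma}

\begin{proof}
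By \eqref{nuc}, $|\ddot A|\le\frac{d^2}{dt^2}\|A\|_*$, and $\frac d{dt}\|A\|_*$ is bounded. So $\ddot A$ is integrable.

Let $e\in\ker A_\infty^\top$ be a unit vector and put $\lambda=|A^\top e|$. Then $\frac12\frac{d^2}{dt^2}\lambda^2=|\dot A^\top e|^2+(\det A)^{1-\gamma}$, so $\lambda\ddot\lambda\ge(\det A)^{1-\gamma}$. Since $\dot\lambda\to0$, the convex function $\lambda$ is decreasing, and
\[
\int_0^\infty t(\det A)^{1-\gamma}dt\le\lambda(0)\int_0^\infty t\ddot\lambda\,dt\le\lambda(0)^2 .
\]
As $A^\top$ is bounded on $\ker A_\infty^\top$, Hadamard's inequality gives $\det A\lesssim(1+t)^r$. The integral can then converge only if $r(\gamma-1)>2$.
\end{proof}

From now on $r<3$ and $n=3-r$. Multiplying $A$ on both sides by rotations, we may assume $A_\infty=\diag(P_0,0)$, with $P_0$ a positive diagonal $r\times r$ matrix. Put $\sigma=1/t$ and $\sA(\sigma)=A(t)/t$, and let primes denote $\sigma$-derivatives. Then
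\begin{equation}\label{aode}
\sA''=\Phi\,\sA^{-\top},\qquad \Phi=\sigma^{\beta-2}(\det\sA)^{1-\gamma},
\end{equation}
and the measures transform as
\begin{equation}\label{meas}
t|\ddot A|\,dt=|\sA''|\,d\sigma,\quad (\det A)^{\frac{1-\gamma}2}dt=\frac{\sqrt\Phi}{\sigma}\,d\sigma,\quad (\det A)^{\frac{1-\gamma}2}|A^{-1}|\,dt=\sqrt\Phi\,|\sA^{-1}|\,d\sigma .
\end{equation}
The function $\frac12|\sA'|^2+\alpha\Phi$ has derivative $\alpha(\beta-2)\Phi/\sigma\ge0$. Hence $\sA'$ and $\Phi$ are bounded on $(0,1]$, and $\Phi/\sigma$ is integrable there. By \eqref{nuc}, $\sA''$ is integrable too. So $\sA\in C^1[0,1]$, with $\sA(0)=A_\infty$. We set $A_0=\sA'(0)$.

For small $\sigma$ write
\[
\sA=\begin{pmatrix}P&Q\\R&S\end{pmatrix},\qquad U=RP^{-1},\qquad V=P^{-1}Q,\qquad B=S-RP^{-1}Q .
\]
Then $\det\sA=\det P\det B$, $B(0)=0$, and $B'(0)=B_1$ is the lower right $n\times n$ block of $A_0$. Put $Y=(P',Q',R')$. The formula for the inverse of a block matrix turns \eqref{aode} into
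\begin{align}
Y'&=\Phi\,\big(P^{-\top}+U^\top B^{-\top}V^\top,\ -U^\top B^{-\top},\ -B^{-\top}V^\top\big),\label{Yeq}\\
B''&=\Phi\big[(\mathrm{Id}+UU^\top)B^{-\top}(\mathrm{Id}+V^\top V)+UP^{-\top}V\big]-g,\qquad g=2U'PV' .\label{Beq}
\end{align}
Define
\[
p=\frac{\beta}{n(\gamma-1)+2}\in\Big(1,\frac3n\Big),\qquad f_0=(\det P_0)^{1-\gamma},\qquad g_0=g(0).
\]
Here $p>1$ is equivalent to $r(\gamma-1)>2$. The exponent $p$ is chosen so that $\Phi\simeq\sigma^{2p-2}$ when $\det B\simeq\sigma^{np}$. Distinguishing whether or not $|B^{-1}|\le\sigma^{-p}$, we find
\begin{equation}\label{split}
\Phi\lesssim\sigma^{2p-2}+\sigma^p\,\Phi|B^{-1}| .
\end{equation}

\begin{lemma}\label{LA2}
\begin{enumerate}
\item[(i)] $A=tA_\infty+A_0+o(1)$, and $\int_0^\infty\big(t|\ddot A|+(\det A)^{(1-\gamma)/2}\big)dt<\infty$.
\item[(ii)] If $B_1$ is invertible, the horizon is finite.
\item[(iii)] If $r(\gamma-1)>2$, every pair $(P_0,A_0)$ with $\det B_1>0$ arises from a solution of \eqref{ode}.
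\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{split}, $\sqrt\Phi/\sigma\lesssim\sigma^{p-2}+\Phi|B^{-1}|\le\sigma^{p-2}+|\sA''|$. With \eqref{meas} this gives (i).

If $B_1$ is invertible, then $|\sA^{-1}|\lesssim\sigma^{-1}$ and $\Phi\simeq\sigma^{r(\gamma-1)-2}$. So $\sqrt\Phi|\sA^{-1}|$ is integrable, which is (ii).

For (iii) write $\sA=A_\infty+\sigma A_0+\varphi$, with $\sup|\varphi|/\sigma$ small. The same bounds show that the right side of \eqref{aode} is $O(\sigma^{r(\gamma-1)-3})$, and that its derivative with respect to $\varphi$ is $O(\sigma^{r(\gamma-1)-4})$. Integrating twice from $0$ defines a contraction in the norm $\sup|\varphi|/\sigma$ on a short interval. The resulting solution of \eqref{ode} extends to all $t$.
\end{proof}

\begin{proposition}\label{Pdense}
If $B_1=0$, then either $A$ has a finite horizon, or $(A(0),\dot A(0))$ is a limit of data of affine motions with the same $A_\infty$ and invertible $B_1$.
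\end{proposition}

\begin{proof}
Fix $O\in\mathrm{SO}(n)$, to be chosen in Step 3 if $n=2$. For $\epsilon>0$ let $\sA_\epsilon$ be the solution from Lemma \ref{LA2}(iii) with
\begin{equation}\label{epsdata}
\sA_\epsilon(0)=A_\infty,\qquad \sA_\epsilon'(0)=A_0+\epsilon\diag(0,O).
\end{equation}
We show that a subsequence converges as $\epsilon\to0$. We then identify the limit with $\sA$, except in one case where the horizon is finite.

\medskip\noindent\textbf{Step 1. Uniform bounds.} Consider any solution with the data \eqref{epsdata}, where $\epsilon\ge0$ is small. Put
\[
\mu(\sigma)=\sup_{(0,\sigma]}\big(|B'|^2+\Phi\big)^{1/2},\qquad L(\sigma)=\int_0^\sigma\Phi|B^{-1}| .
\]
We claim that, on an interval $(0,\sigma_0]$ and with a constant both independent of $\epsilon$,
\begin{equation}\label{muL}
\mu+L\lesssim\epsilon+\sigma^{p-1}+|g_0|\sigma .
\end{equation}
Assume as a bootstrap that $|\sA'|\le|A_0|+1$. Then $U,V,B=O(\sigma)$ and $|\sA''|\lesssim\Phi|B^{-1}|$. By \eqref{Yeq}, $|Y-Y(0)|\lesssim\sigma L$, and so $g=g_0+O(\sigma+\sigma L)$. By \eqref{Beq},
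\begin{equation}\label{Gerr}
B''=\Phi B^{-\top}+\mathcal G,\qquad \int_0^\sigma|\mathcal G|\lesssim\Gamma+\sigma^2L,\qquad \Gamma:=|g_0|\sigma+\sigma^2 .
\end{equation}
Applying \eqref{nuc} to $B$ and taking $\sigma_0$ small, we get $L\lesssim\mu+\Gamma$. Next,
\[
\big(\tfrac12|B'|^2+\alpha\Phi\big)'\lesssim\Phi/\sigma+|B'||\mathcal G| .
\]
We have $|B'(0)|=\epsilon\sqrt n$. Also $\Phi\to0$ along a sequence $\sigma\to0$, because $\Phi/\sigma$ is integrable. Integrating and using \eqref{split} gives
\[
\mu^2\lesssim\epsilon^2+\sigma^{2p-2}+\sigma^{p-1}L+\mu(\Gamma+\sigma^2L).
\]
Since $\sigma^2\le\sigma^{p-1}$, the last two estimates imply \eqref{muL}. The bound $|\sA'-\sA'(0)|\lesssim L$ then closes the bootstrap.

By \eqref{muL}, $\det\sA_\epsilon$ is bounded below on compact subsets of $(0,\sigma_0]$. So a subsequence converges to a solution $\tilde\sA$. The bound on $L$ shows that $\tilde\sA(0)=A_\infty$ and $\tilde\sA'(0)=A_0$. If $\tilde\sA=\sA$ near $\sigma=0$, the proposition follows from continuous dependence for \eqref{ode}.

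Both $\sA$ and $\tilde\sA$ satisfy \eqref{muL} with $\epsilon=0$, and $g=g_0+O(\sigma)$ for both. Let $D_Y(\sigma)=\sup_{(0,\sigma]}|Y-\tilde Y|$. The differences of $P,U,V$ for the two solutions are $O(\sigma D_Y)$, and $g-\tilde g=O(D_Y)$.

\medskip\noindent\textbf{Step 2. The case $p\le2$ or $g_0=0$.} Write $B=\sigma^p\theta$, and let dots now denote derivatives in $\tau=\log\sigma$. By \eqref{muL}, $\theta$ stays in a compact subset of $\mathrm{GL}^+(n)$ and $\dot\theta$ is bounded. Equation \eqref{Beq} becomes
\[
\ddot\theta+(2p-1)\dot\theta+\nabla W(\theta)=\mathcal R,\qquad
W(\theta)=\tfrac12p(p-1)|\theta|^2+\alpha f_0(\det\theta)^{1-\gamma}+g_*\theta .
\]
The term $g_*\theta$ is present only if $p=2$, which forces $n=1$, and then $g_*=g_0$. The remainder satisfies $\mathcal R=O(\sigma^\nu)$ for some $\nu\in(0,1]$. For $n=1$ the function $W$ has a single critical point. For $n=2$ its critical points form a circle $\lambda_0\mathrm{SO}(2)$. In both cases all critical points are global minima.

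The energy $E=\frac12|\dot\theta|^2+W(\theta)-\min W$ is bounded, and $\dot E=-(2p-1)|\dot\theta|^2+\langle\mathcal R,\dot\theta\rangle$. So $\dot\theta$ is square integrable near $\tau=-\infty$. Every limit of translates of $\theta$ as $\tau\to-\infty$ is therefore a constant solution, that is, a critical point of $W$. Hence $E\to0$, and integrating from $-\infty$ gives $\sqrt E\lesssim\sigma^\nu$. It follows that
\[
|\theta-\theta_0|+|\dot\theta|\lesssim\sigma^\nu
\]
for some minimum $\theta_0$ of $W$. The same holds for $\tilde\theta$, with a minimum $\tilde\theta_0$.

Suppose that $\tilde\theta_0=\theta_0$, which is automatic if $n=1$. Let $\varphi=\theta-\tilde\theta$ and $D(\sigma)=\sup_{(0,\sigma]}|\varphi|$. By \eqref{Yeq}, $|Y'-\tilde Y'|\lesssim\sigma^{p-1}(D_Y+D)$, so $D_Y\lesssim\sigma^pD$. Consequently
\[
|\mathcal R-\tilde{\mathcal R}|\lesssim\sigma D+(\sigma+\sigma^{2-p})D_Y\lesssim\sigma D,\qquad
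\ddot\varphi+(2p-1)\dot\varphi+\nabla^2W(\theta_0)\varphi=O(\sigma^\nu D).
\]
The Hessian is nonnegative and $\varphi,\dot\varphi\to0$ as $\tau\to-\infty$. The energy estimate for this linear equation gives $|\dot\varphi|\lesssim\sigma^\nu D$, and so $D\lesssim\sigma^\nu D$. Thus $D=D_Y=0$ for small $\sigma$, and $\tilde\sA=\sA$.

\medskip\noindent\textbf{Step 3. The angle when $n=2$.} Here $p<\frac32$, so Step 2 applies. Choose $O=\theta_0/\lambda_0$. We must show that $\tilde\theta_0=\theta_0$. For the solution $\sA_\epsilon$ put
\[
z=B_{11}+B_{22}+i(B_{21}-B_{12}),\qquad\text{so that}\qquad |z|^2=|B|^2+2\det B .
\]
By \eqref{Gerr}, $z''=(\Phi/\det B)\,z+h$, where $\int_0^\sigma|h|\lesssim\sigma$.

We claim that $|z|\simeq\epsilon\sigma+\sigma^p$. The upper bound follows from \eqref{muL}. If $\sigma^{p-1}\ge\epsilon$, the bound on $\Phi$ in \eqref{muL} gives $\det B\gtrsim\sigma^{2p}$. If $\sigma^{p-1}\le\epsilon$, then $\sigma\le\epsilon^2$, and $|z|''\ge-|h|$ gives $|z|\ge2\epsilon\sigma-C\sigma^2\ge\epsilon\sigma$. This proves the claim.

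Now $(|z|^2(\arg z)')'=\operatorname{Im}(\bar zh)$. Hence $|(\arg z)'|\lesssim\sigma/(\epsilon\sigma+\sigma^p)\le\sigma^{1-p}$. So $\arg z$ differs from the angle of $O$ by at most $C\sigma^{2-p}$, uniformly in $\epsilon$. Passing to the limit gives $\tilde\theta_0=\lambda_0O=\theta_0$.

\medskip\noindent\textbf{Step 4. The case $p>2$ and $g_0\ne0$.} Now $n=1$ and $\gamma>5$. Equation \eqref{Beq} is the scalar equation
\[
B''=fB^{-\gamma}-g_1,\qquad f=\sigma^{\beta-2}(\det P)^{1-\gamma}(1+|U|^2)(1+|V|^2),\qquad g_1=g-\Phi UP^{-\top}V .
\]
Here $f=f_0\sigma^{\beta-2}(1+O(\sigma))$, $f'/f=(\beta-2)/\sigma+O(1)$, and $g_1=g_0+O(\sigma)$.

If $g_0<0$, then $B\gtrsim\sigma^2$. So $\sqrt\Phi|\sA^{-1}|\lesssim\sigma^{(\gamma-7)/2}$ is integrable, and the horizon is finite.

Let $g_0>0$. Put $q=(\beta-2)/\gamma\in(2,3)$, $\nu=\min(q-2,3-q)$ and $\lambda_0=(f_0/g_0)^{1/\gamma}$. Let $b$ be any $C^2$ function with
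\begin{equation}\label{bcomp}
b=\lambda_0\sigma^q(1+O(\sigma^\nu)),\qquad b'/b=q/\sigma+O(\sigma^{\nu-1}),
\end{equation}
and let $\varrho=fb^{-\gamma}-g_1-b''$. We claim that
\begin{equation}\label{rel}
|B'-b'|(\sigma)\lesssim\int_0^\sigma|\varrho| .
\end{equation}
To see this, set
\[
h_0(x)=\alpha(x^{1-\gamma}-1)+x-1,\qquad h_1(x)=x^{-\gamma}-1+\gamma(x-1).
\]
Then $h_1\ge\gamma h_0\ge0$, since $h_1-\gamma h_0$ vanishes at $x=1$ and has derivative $\gamma x^{-\gamma-1}(x-1)$. The relative energy $H=\frac12(B'-b')^2+fb^{1-\gamma}h_0(B/b)$ tends to $0$ as $\sigma\to0$ by \eqref{muL}. Because $\gamma q=\beta-2$,
\[
H'=\varrho\,(B'-b')+fb^{1-\gamma}\Big(\frac{f'}fh_0(B/b)-\frac{b'}bh_1(B/b)\Big)\le|\varrho|\sqrt{2H}+C\sigma^{\nu-1}H .
\]
Gr\"onwall's inequality gives \eqref{rel}.

First take $b=\lambda_0\sigma^q(1+\lambda_1\sigma^{q-2})$, where $\lambda_1=-\lambda_0q(q-1)/(\gamma g_0)$. Then $\varrho=O(\sigma^{q-2+\nu})$, and \eqref{rel} shows that $B$ itself satisfies \eqref{bcomp}. By the same argument, so does $\tilde B$.

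Next take $b=\tilde B$, and let $D=D_Y+\sup_{(0,\sigma]}|B'-\tilde B'|$, so that $|B-\tilde B|\le\sigma D$. Then $\varrho=(f-\tilde f)\tilde B^{-\gamma}-(g_1-\tilde g_1)=O(D)$, and \eqref{rel} gives $|B'-\tilde B'|\lesssim\sigma D$. Since $\Phi\simeq B\simeq\tilde B\simeq\sigma^q$, equation \eqref{Yeq} gives
\[
|Y'-\tilde Y'|\lesssim\sigma\big(D_Y+\sigma^{-q}|B-\tilde B|\big)\lesssim\sigma^{2-q}D .
\]
Altogether $D\lesssim\sigma^{3-q}D$. Hence $D=0$ for small $\sigma$, and $\tilde\sA=\sA$.
\end{proof}

\section{Commutators}\label{Acomm}

In this appendix $c$ denotes coefficients that are polynomials in the derivatives of $w$.

\begin{lemma}\label{Lcomm}
Let $|Z|\le N$ and $a=a(Z)$.
\begin{enumerate}
\item[(i)] $\pa_kZ=Z\pa_k+\sum c\,Z'\pa_l$, where $|Z'|<|Z|$ and $a(Z')\le a$.
\item[(ii)] $\int w^{\alpha+a}|Z\cP_\alpha\bT-\cP_{\alpha+a}Z\bT|^2\lesssim\|\bT\|_{N,1+\alpha}^2$.
\item[(iii)] Under \eqref{apriori}, $Z\cN_w(\eta)=\cP_{\alpha+a}(\Sigma'(F)[DZ\eta])+\mathcal R_Z$, where $\int w^{\alpha+a}|\mathcal R_Z|^2\lesssim\|F\|_{N,1+\alpha}^2$.
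\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows by induction, since $[\pa_k,X]=\sum c\,\pa_l$ for $X=X_{ij}$.

For (ii), direct computation and $Xw=0$ give
\begin{align*}
\pa_j\cP_q\bT&=\cP_{q+1}\pa_j\bT+X_{jk}\bT^k+(1+q)\pa_j\pa_kw\,\bT^k,\\
X\cP_q\bT&=\cP_qX\bT+w[X,\pa_k]\bT^k+(1+q)(X\pa_kw)\bT^k .
\end{align*}
By induction on $|Z|$, the commutator in (ii) is a sum of terms of three types:
\begin{itemize}
\item $cZ'\bT$ with $|Z'|\le|Z|$ and $a(Z')\le a-1$;
\item $cwZ'\bT$ with $|Z'|\le|Z|$ and $a(Z')\le a+1$;
\item $cZ'\bT$ with $|Z'|\le|Z|-1$ and $a(Z')\le a$.
\end{itemize}
The first two types are bounded directly by $\|\bT\|_{N,1+\alpha}$. For the third we apply Lemma \ref{Lhardy}(i) once.

For (iii), consider a product $\Pi=c\,\phi(F)\,Z_1F\cdots Z_jF$. Here $\phi$ is smooth, each $|Z_i|\le N$, $\sum|Z_i|\le N+1$, and $\sum a(Z_i)\le b$. All words but the longest have length at most $m$, so \eqref{apriori} gives
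\begin{equation}\label{prod}
\int w^{1+\alpha+b}|\Pi|^2\lesssim\|F\|_{N,1+\alpha}^2 .
\end{equation}
This includes $j=0$, because $|F|$ is bounded below. In particular $\|\Sigma(F)\|_{N,1+\alpha}\lesssim\|F\|_{N,1+\alpha}$.

By (ii), it remains to bound $\cP_{\alpha+a}\mathbf S$, where $\mathbf S=Z\Sigma(F)-\Sigma'(F)[DZ\eta]$. By the chain rule and (i), both $\mathbf S$ and $D\mathbf S$ are sums of products $\Pi$ with $b=a+1$. Lemma \ref{Lhardy}(i) and \eqref{prod} now give
\[
\int w^{\alpha+a}|\cP_{\alpha+a}\mathbf S|^2\lesssim\int w^{\alpha+a+2}(|\mathbf S|^2+|D\mathbf S|^2)\lesssim\|F\|_{N,1+\alpha}^2 .\qedhere
\]
\end{proof}

\section{Weighted spaces and Hardy inequalities}\label{Ahardy}

\begin{lemma}\label{Lhardy}
Let $f\in C^\infty(\bar\Omega)$.
\begin{enumerate}
\item[(i)] If $q>-1$, then $\int w^q|f|^2\lesssim\int w^{q+2}(|f|^2+|Df|^2)$. Hence $\|f\|_{n,q}\lesssim\|f\|_{n+1,q+1}$.
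\item[(ii)] $[Df]_n\lesssim\|f\|_{n+\ell,\alpha}$ and $\|f\|_{C^k}\lesssim\|f\|_{2k+\ell,\alpha}$.
\item[(iii)] For every $\ve>0$, $\|f\|_{N-1,\alpha}\le\ve\|f\|_{N,\alpha}+C_\ve\|f\|_{L^\infty}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), integrate $\dv(w^{q+1}f^2\nabla w)$ over $\Omega$. Then use $|\nabla w|^2+w^2\gtrsim1$ and the Cauchy--Schwarz inequality.

For (ii), each $y\in\Omega$ is the vertex of a cone in $\Omega$, of fixed size and aperture, on which $w\gtrsim w(y)$. Let $a=a(Z)$ and $j=\lceil\alpha\rceil+3$. The embedding $H^2\subset L^\infty$ on this cone, followed by $j$ applications of (i), gives
\[
w(y)^a|ZDf(y)|^2\lesssim\sum_{i\le2}\int w^a|D^iZDf|^2\lesssim\sum_{i\le j+2}\int w^{a+2j}|D^iZDf|^2 .
\]
The words on the right have at most $a+j+3$ Cartesian factors, and $a+2j\ge\alpha+a+j+3$. This proves the first bound. For the second, use $H^{k+2}\subset C^k$ and apply (i) $k+2+\lceil\alpha\rceil$ times.

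For (iii), the contribution of $\{w<h\}$ to $\|f\|_{N-1,\alpha}$ is at most $h^{1/2}\|f\|_{N-1,\alpha-1}\lesssim h^{1/2}\|f\|_{N,\alpha}$. On an interior subdomain containing $\{w\ge h\}$, interpolate between $H^N$ and $L^2$.
\end{proof}

\end{document}
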